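\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{eg}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}

\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\bA{\mathbb A}\def\GG{\mathbb G}
\def\TT{\mathbb T}\def\LL{\mathbb L}\def\HH{\mathbb H}\def\UU{\mathbb U}\def\YY{\mathbb Y}
\def\cO{\mathcal O}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cG{\mathcal G}\def\cP{\mathcal P}
\def\cV{\mathcal V}\def\cW{\mathcal W}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\sX{\mathsf X}\def\sU{\mathsf U}\def\sZ{\mathsf Z}
\def\fa{\mathfrak a}\def\fn{\mathfrak n}\def\ft{\mathfrak t}\def\fm{\mathfrak m}
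\def\gl{\mathfrak{gl}}\def\one{\mathbf 1}\def\tN{\widetilde N}\def\dR{\mathrm{dR}}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Obs}{Obs}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Instantons and Seiberg duality for holomorphic gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct instanton corrections to the local operators of the holomorphic twist of supersymmetric QCD, and we prove that the corrected operators satisfy Seiberg duality.
For every $0<N<F$ we build, from Hecke modifications of perfect complexes on $\CC^2$, a cochain complex over $\CC[\Lambda^{\pm1}]$ with two filtrations, both finite in every charge sector.
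One expands the complex in powers of $\Lambda$ around the perturbative $SU(N)$ theory with $F$ flavors.
The other expands it in powers of $\Lambda^{-1}$ around the perturbative $SU(F-N)$ theory with mesons.
Taking Euler characteristics recovers Rains's transformation of elliptic hypergeometric integrals.
The quantization rests on an existence and uniqueness theorem for semi-infinite volume forms, whose uniqueness half is a large $N$ computation with higher Kac-Moody algebras.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{}

An $N$-dimensional quotient of $\CC^F$ is the same thing as a subspace of dimension $\tN=F-N$.
Seiberg \cite{Sei} predicted a quantum counterpart of this elementary fact.
Four-dimensional $\mathcal N=1$ gauge theory with group $SU(N)$ and $F$ flavors, the \emph{electric} theory, should have the same low energy behavior as an $SU(\tN)$ theory with $F$ flavors and a matrix of mesons, the \emph{magnetic} theory.
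The holomorphic twist of either one is a $\beta\gamma$ system on $\CC^2$ in which a higher Kac-Moody symmetry \cite{FHK,GW1} has been gauged.
So one can ask a mathematical question: do the two twisted theories have the same local operators?

Eager \cite{Eag} conjectured that they do, even as factorization algebras, and the survey of Gwilliam and Williams \cite{GW2} closes with this problem.
The Euler characteristics are known to agree, since Dolan and Osborn \cite{DO} identified their equality with integral identities of Spiridonov \cite{Spi} and Rains \cite{Rai}.
To go further one has to face instantons, which are expected to add new terms to the perturbative differential \cite{BGKWWY}.
Khan \cite{Kha} has proposed such a term by hand for pure $\mathcal N=2$ gauge theory with group $SU(2)$, but we know of no general construction.

This paper has two aims:
\begin{enumerate}
\item to define the instanton corrections, to all orders, in terms of moduli of sheaves;
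\item to prove that the corrected electric and magnetic operators agree, for all ranks and charges.
\end{enumerate}

Operators are graded by the characters, or \emph{weights}, of a torus $T$.
Its coordinates are $p,q$ for rotations of $\CC^2$ and $s_1,\dots,s_F,t_1,\dots,t_F$ for the flavors; we put $\mathbf s=\prod s_i$ and $\mathbf t=\prod t_i$.
Write $\Obs_E$ and $\Obs_M$ for the perturbative quantum operators of the two theories (Definition~\ref{dfn:obs}).

\begin{mainthm}
Let $0<N<F$.
Definition~\ref{dfn:H} produces a $T$-graded cochain complex $\cH$ with an invertible operator $\Lambda$, canonical up to a scalar, of weight $(pq)^{N-F}\mathbf{st}$ and cohomological degree $2N-2F$.
\begin{enumerate}
\item There is a decreasing filtration of $\cH$ whose $n$th graded piece is $\Lambda^n\Obs_E$.
\item There is an increasing filtration of $\cH$ whose $n$th graded piece is $\Lambda^n\Obs_M$.
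\item In each weight both filtrations are finite, and $H^*(\cH)$ is finite dimensional.
\end{enumerate}
Consequently there are differentials, locally finite in $\Lambda$, and a $\CC[\Lambda^{\pm1}]$-linear quasi-isomorphism
\[
\Big(H^*(\Obs_E)[\Lambda^{\pm1}],\ \sum_{n\ge1}\Lambda^n d_{E,n}\Big)\ \simeq\
\Big(H^*(\Obs_M)[\Lambda^{\pm1}],\ \sum_{n\ge1}\Lambda^{-n} d_{M,n}\Big).
\]
\end{mainthm}

Three things are not claimed.
We treat local operators as a graded complex, with an action of the modes of the baryons, and we do not construct the factorization product.
The complex $\cH$ is our definition of the instanton corrections; it is not derived from a path integral.
Finally, our perturbative quantization is algebraic, and we do not compare it with heat kernel renormalization.

We now explain the construction informally, from two sides.

\subsection*{The picture from gauge theory}

A holomorphic cotangent theory on $\CC^2$ is specified by a target stack $Y$.
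Its classical local operators are the functions on jets of maps to $T^*[1]Y$.
Following Costello \cite{Cos}, a quantization amounts to a volume form on the space of maps to $Y$.
Local operators are states on the $3$-sphere, so the relevant space is $\Map(\CC^2\setminus0,Y)$.
The volume form is then semi-infinite, since we want functions in the directions that extend over the origin and distributions in the others.
For $Y=[V/G]$ the outcome is a model for the semi-infinite cohomology of the higher current algebra $\mathfrak g\otimes R\Gamma(\CC^2\setminus0,\cO)$ with coefficients in a $\beta\gamma$ system.
Obstructions of this kind are studied by Kapranov and Vasserot \cite{KV2} for curves, and by Hennion \cite{Hen} in higher dimensions.

Perturbation theory sees only the formal neighborhood of the fields that extend over the origin.
It has an axial symmetry, which instantons violate by a definite amount.
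The weight of $\Lambda$ in the theorem is exactly this amount, and $\Lambda\leftrightarrow\Lambda^{-1}$ is Seiberg's relation between the electric and magnetic scales.
Neither fact is put in by hand.
Both come out of a determinant computation, Lemma~\ref{lem:axial}.

\subsection*{The picture from moduli of sheaves}

Think of the quarks as a map $Q\colon\cO^F\to E$.
In the electric theory $E$ is a vector bundle.
In the magnetic theory $Q$ is surjective, and the gauge bundle is its kernel.
If $E$ is allowed to be a two-term complex, both theories become open parts of one target.
This use of complexes goes back to Berenstein and Douglas \cite{BD}; see also \cite{AIVW}.
On a surface it admits torsion-free sheaves, which are the usual regularization of small instantons \cite{Nek}.

A generic field on $\CC^2\setminus0$ now has many extensions over the origin.
They form a poset, running from the image of $Q$ up to the reflexive hull of $E$.
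The top is electric and the bottom is magnetic.
Chains of extensions whose total quotient is killed by the maximal ideal form a simplicial complex, much like an affine building, and $\cH$ is its chain complex with coefficients in local operators.
The colength is a Morse function, in the sense of Bestvina and Brady \cite{BB}.
Ascending links are contractible except at electric vertices, and descending links are contractible except at magnetic ones.
The duality is thus the symmetry between a Morse function and its negative.
The links are derived Grassmannians, of the kind studied by Toda \cite{Tod} and Jiang \cite{Jia}.

The real work lies in making the coefficients coherent (Section~\ref{sec:vol} and the appendices) and in showing that both expansions terminate (Section~\ref{sec:dual}).

\subsection*{Conventions}

We work over $\CC$, with derived prestacks that are locally almost of finite type and admit deformation theory \cite{GR}.
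Put $D=\bA^2$ and $D^\circ=\bA^2\setminus0$; maps from either one to an Artin stack form such a prestack.
A \emph{sheaf} is an ind-coherent sheaf, equivariant for the torus under discussion.
Pullback means $f^!$, the tensor product is $\otimes^!$, and its unit is $\one$.
Quasi-coherent complexes are viewed as sheaves through their action on $\one$.
We write $\Gamma(M)=\bigoplus_\chi\Hom(\chi\one,M)$, summing over characters.
The formal completion of $X'$ along $X\to X'$ is $X_\dR\times_{X'_\dR}X'$.
We use three facts from \cite[Vol.~II, Chs.~3, 7, 9]{GR}.
\begin{itemize}
\item[(F1)] If $f$ is a nil-isomorphism, or is inf-schematic and nil-proper, then $f^!$ has a left adjoint $f_*$ satisfying base change and the projection formula. Sheaves descend along nil-isomorphisms.
\item[(F2)] Let $\iota\colon X\to X'$ be a nil-isomorphism with relative tangent complex $\fa$. The functor $\iota^!\iota_*$ has an exhaustive filtration with graded pieces $\Sym^n(\fa)\otimes-$. The sheaf $\one_{X'}$ has an exhaustive filtration $\one_{\le n}$ with graded pieces $\iota_*\Sym^n(\fa[1])$. A function vanishing on $X$ lowers the latter filtration by one, and acts on the graded pieces by contraction with its differential.
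\item[(F3)] If $f$ is schematic, proper and quasi-smooth, then $\Gamma(f_*M)=\Gamma(\omega_f\otimes M)$, where $\omega_f=\det(\TT_f)^{-1}[\rk\TT_f]$.
\end{itemize}

\section{Hecke modifications of quarks}

This section is geometric.
We introduce the common target, then the stacks of modifications, and finally a vanishing lemma that will control all our infinite sums.

\subsection{One target for two theories}

Let $\cP_N$ be the stack of perfect complexes $E$ of rank $N$ and Tor-amplitude $[-1,0]$.
It is a smooth Artin $2$-stack \cite{TV}.

\begin{dfn}
The stack $P$ classifies $E\in\cP_N$ with a trivialization of $\det E$.
The stacks $Y\to Z\to P$ are obtained by adding first a map $Q$ and then a map $\psi$,
\[
Q\colon\bigoplus_{i=1}^F t_i\cO\to E,\qquad \psi\colon\bigoplus_{i=1}^F \frac{pq}{s_i}\,\cO\to E[1].
\]
Let $C$ be the cone of $Q$.
The \emph{electric locus} $Z_E\subset Z$ is the open substack where $H^{-1}(E)$ vanishes fiberwise, and the \emph{magnetic locus} $Z_M$ is where $H^0(C)$ does.
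\end{dfn}

The characters in these formulas specify the action of $T$.
The coordinates on $D$ have weights $p^{-1},q^{-1}$.

Let $Y_E,Y_M\subset Y$ be the preimages of the two loci.
Then $Y_E=[(V\oplus V[1])/SL_N]$ with $V=\Hom(\CC^F,\CC^N)$.
Hence $T^*[1]Y_E=T^*[1][(V\oplus V^*)/SL_N]$, which is the target of the electric theory.
The antiquark $\widetilde Q$ is the momentum conjugate to $\psi$.

Over $Z_M$ we have $E=[K\xrightarrow{\xi}\cO^F]$ for a bundle $K$ of rank $\tN$ with fixed determinant.
So $\psi$ has two components, $\widetilde\xi$ valued in $K[2]$ and $\mu$ valued in $\cO^F[1]$, with $d\mu=\xi\widetilde\xi$.
If $M$ is the momentum conjugate to $\mu$, this differential is generated by $\tr(M\xi\widetilde\xi)$.
Thus $T^*[1]Y_M$ is the target of the magnetic theory, with its mesons and superpotential.

\subsection{The Hecke stacks}

Let $\Sigma$ be the poset of finite nonempty subsets of $\ZZ$, and let $i\colon 0\to D$ be the inclusion.

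\begin{dfn}
For $\sigma\in\Sigma$, an $R$-point of $X_\sigma$ consists of
\begin{itemize}
\item[(i)] a chain of maps $(E_a)_{a\in\sigma}$, increasing in $a$, between $D_R$-points of $\cP_N$;
\item[(ii)] an identification of the diagram of cofibers $E_b/E_a$ with $i_*W_{ab}$, where the $W_{ab}$ are the subquotients of a filtered vector bundle on $\Spec R$ and $\rk W_{ab}=b-a$;
\item[(iii)] a map $Q$ into $E_{\min\sigma}$ and a trivialization of the common determinant of the $E_a$.
\end{itemize}
Adding a map $\psi$ into $E_{\min\sigma}[1]$ and completing along $\psi=0$ gives $\sX_\sigma$.
\end{dfn}

The determinants in (iii) are identified as follows.
The line bundle $\det i_*W_{ab}$ is trivial over $D^\circ$.
The stack of filtered bundles is smooth and classical, so in the universal case this trivialization extends uniquely over $D$, and uniqueness makes the extensions coherent.

Items (i) and (ii) are Waldhausen's relative $S_\bullet$-construction, so $\sigma\mapsto\sX_\sigma$ is a functor on $\Sigma^{\rm op}$.
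We call the maps $\sX_\tau\to\sX_\sigma$, for $\tau\supset\sigma$, \emph{faces}.
They commute with the restriction maps
\[
\sX_\sigma\to\cY:=\Map(D^\circ,Y).
\]
For a singleton we write $U=\Map(D,Z)$ and $\sU$.
We put $W=W_{\min\sigma,\max\sigma}$ and call its rank $j$ the \emph{width} of $\sigma$.

\begin{lem}\label{lem:frames}
Let $Z_\sigma^+\to Z$ be the derived scheme of flags of quotients of $C$ of ranks $\max\sigma-a$, for $a\in\sigma$.
Let $Z^-_\sigma\to Z$ be that of flags of subbundles of $pq\,E[-1]$ of ranks $a-\min\sigma$.
The faces to the largest and the smallest vertex give isomorphisms
\[
U\times_ZZ_\sigma^+\ \cong\ X_\sigma\ \cong\ U\times_ZZ^-_\sigma ,
\]
where $U\to Z$ is evaluation at $0$.
All faces $X_\tau\to X_\sigma$ are schematic, proper and quasi-smooth.
\end{lem}

\begin{proof}
Given $E=E_{\max\sigma}$, a map $E\to i_*W$ is a map $i^*E\to W$.
Its fiber has amplitude $[-1,0]$ exactly when the latter is surjective, and a lift of $Q$ to the fiber is a factorization through $i^*C$.
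Given instead $E=E_{\min\sigma}$, an extension of $i_*W$ by $E$ is a map $W\to i^!E[1]=pq\,i^*E[-1]$.
The extension has amplitude $[-1,0]$ exactly when this map is fiberwise injective.
The same holds for flags.

Derived flag schemes of two-term complexes are projective over the base \cite{Jia}, and the $Z^\pm_\sigma$ are smooth stacks by the description in the proof of Lemma~\ref{lem:window}.
Every face is a composite of faces that keep the largest or the smallest vertex, and these are base changes of proper schematic maps between smooth stacks.
\end{proof}

Let $\sZ$ be the completion of $Y$ along $Z$.
In the same way $\sX_\sigma=\sU\times_{\sZ}\sZ^\pm_\sigma$.
Here $\sZ^-_\sigma=Z^-_\sigma\times_Z\sZ$, while on $\sZ^+_\sigma$ the field $\psi$ takes values in $E'[1]$, with $E'={\rm fib}(E\to W)$.

\begin{lem}\label{lem:gysin}
For a face $f\colon\sX_\tau\to\sX_\sigma$ lying over $f_0\colon X_\tau\to X_\sigma$, there is a natural isomorphism $\Gamma(f_*M)\cong\Gamma(\cL_f\otimes M)$, where
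\[
\cL_f=\omega_{f_0}\otimes\det(\nu)^{-1}[-\rk\nu],\qquad \nu=\bigoplus_i\frac{s_i}{pq}\,W_{\min\tau,\min\sigma}.
\]
The same formula holds for $\sZ^\pm_\sigma\to\sZ$, and over open substacks of $\sZ$.
\end{lem}

\begin{proof}
Sheaves on $\sX_\sigma$ are sheaves on $X_\sigma$ with an action of $\Sym(\ft_\sigma)$, where $\ft_\sigma=\bigoplus_i(s_i/pq)\,\Gamma(D,E_{\min\sigma})$.
The functor $f_*$ is induction along $\ft_\tau\to\ft_\sigma$, whose cone is the vector bundle $\nu$, followed by $f_{0*}$.
The Koszul complex gives $\mathcal Hom_{\Sym\nu}(\cO,\Sym\nu)=\det(\nu)^{-1}[-\rk\nu]$.
This class defines a natural map from the twisted $\ft_\tau$-cohomology of $M$ to the $\ft_\sigma$-cohomology of the induced module.
It is an isomorphism, because $\ft_\tau$ is connective and so $\ft_\sigma\cong\ft_\tau\oplus\nu$ on any affine test scheme.
Now apply (F3).
\end{proof}

\subsection{A window lemma}

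The next lemma is an instance of the weight arguments of Teleman \cite{Tel} and Halpern-Leistner \cite{HL}.
We state it so that it covers both halves of Lemma~\ref{lem:frames}.

For $r\in\ZZ$ and $F\ge0$, let $\cZ_r$ classify $C\in\cP_{-r}$ with a map $C\to\cO^F[1]$.
Let $S_k$ be the stratum where $\dim H^0(C)=k$, and let $\cZ_r^{\le k}$ be the quasi-compact open substack $S_0\cup\dots\cup S_k$.
Let $g\colon\cZ_{r,\sigma}\to\cZ_r$ be the scheme of flags of quotients of $C$ of ranks $\max\sigma-a$.
Let $\kappa\colon\cZ_{r,\sigma}\to\cZ_{r+j}$ record $C'={\rm fib}(C\to W)$.
Since $\dim H^0(C)=\dim H^0(C')+j$, the preimage of $\cZ_r^{\le k}$ under $g$ is the preimage of $\cZ_{r+j}^{\le k-j}$ under $\kappa$.
A \emph{monomial of length $\ell$} is a tensor product of $\ell$ factors, each of which is $C$, a subquotient of the flag, or the dual of one of these.

\begin{lem}\label{lem:window}
Let $\cV$ be a monomial of length $\ell$, and let $b\in\ZZ$.
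\begin{enumerate}
\item The complex $\kappa_*\big(\cV\otimes(\det C)^b\otimes\Sym^n(\TT_g[1])\big)$ vanishes for $n\gg0$. Moreover $\kappa_*\cV$ is built, by cones and retracts, from monomials whose length is bounded in terms of $\ell$ and $\sigma$.
\item For $r\ge1$, the local cohomology $\Gamma_{S_k}(\cZ_r^{\le k},\cV\otimes(\det C)^b)$ is finite dimensional. It vanishes if $k(r+k)>\ell+k|b|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W_1,W_2,\dots$ be the graded pieces of the flag, starting next to $C'$, and put $E'={\rm fib}(C'\to\cO^F[1])$.
The map $\cZ_{r,\sigma}\to\cZ_{r+j}\times\prod BGL(W_a)$ is a tower of total spaces of the complexes $\Hom(W_a,E')[1]$ and $\Hom(W_a,W_{a'})[1]$, for $a'<a$.
Let $\GG_m$ act on $W_a$ with weight $a$.
The linear functions on this tower have positive weight.
So does $\TT_g$, which is built from $\Hom(C',W_a)$ and $\Hom(W_{a'},W_a)$.
The functor $\kappa_*$ takes invariants, so only boundedly many of these factors can occur.
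This proves (1).

For (2), take $\sigma=\{0,k\}$.
Over $\cZ_r^{\le k}$ the map $g$ is the closed embedding of $S_k$.
There $C'=K'[1]$ for a bundle $K'$ of rank $r+k$, and the normal bundle is $\Hom(K',W)$.
Local cohomology is filtered by the symmetric powers of the normal bundle, tensored with its determinant, and that determinant has weight $k(r+k)$.
The weights of $\cV\otimes(\det C)^b$ are at least $-\ell-k|b|$, which gives the vanishing.
In general finitely many terms survive.
Each is the cohomology of a perfect complex on $[\Hom(K',\CC^F)/GL(K')]$, and so is finite dimensional.
\end{proof}

The stack $Z$ is a $\GG_m$-torsor in two ways: over $\cZ_{\tN}$ by means of $C$, and over $\cZ_N$ by means of $(E^\vee[1],Q^\vee)$.
The flag schemes pull back to $Z^+_\sigma$ and $Z^-_\sigma$, up to reindexing.
We obtain two stratifications $S^\pm_k$ of $Z$, with
\[
S_0^+=Z_M,\qquad S^-_0=Z_E .
\]
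Scaling all the $t_i$ at once acts on the base of either torsor by an inner automorphism.
Hence, in a fixed weight, sections of a monomial upstairs are sections of its twist by a single power $(\det C)^b$ downstairs.
So Lemma~\ref{lem:window} applies to $Z$ one weight at a time.

\section{Semi-infinite volume forms}\label{sec:vol}

We now quantize.
A volume form will be a rule for integrating sheaves on the formal neighborhood of $\sX_\sigma$ in $\cY$, which reduces to taking sections on $\sX_\sigma$ itself.

\subsection{Loop order and spin}

Let $X=\sX_\sigma$, and let $\fa$ be the relative tangent complex of $X\to\cY$.
To keep track of loop order we deform to the normal bundle.
Put $X^\flat=X\times\bA^1$.
Let $X^\sharp$ be the formal completion, along $X^\flat$, of the prestack over $\bA^1$ with points
\[
(R,\hbar)\mapsto\cY(R)\times_{\cY(R/\hbar)}X(R/\hbar).
\]
This construction is functorial in the map $X\to\cY$.
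We enlarge $T$ by a factor $\GG_m$ for which $\hbar$ has weight $v$.
Then $\iota\colon X^\flat\to X^\sharp$ is a nil-isomorphism with relative tangent complex $\fa v$.
We write $\fn=\fa[1]$.

Call a sheaf on $X$ or $X^\flat$ \emph{tautological} if it lies in the thick subcategory generated by tensor products of characters, of the complexes $i^*E_a$ and $W_{ab}$, and of their duals.
One may equally use a single $i^*E_a$, since the others differ from it by Koszul complexes on the $W_{ab}$.
Faces pull back tautological sheaves to tautological sheaves.

On $\sU$ we have $\fa=R\Gamma_0(D,\TT_Y)$, the local cohomology at the origin.
It is the colimit of the tautological complexes $\fa_m=R\!\Hom(\cO/\fm^m,\TT_Y)$, and its graded pieces are $\TT_Y[-2]\,p^aq^b$ with $a,b\ge1$.
On $\sX_\sigma$ the complex $\fa$ is an extension of this one, for the largest vertex, by the tautological complex $\TT(\sX_\sigma/\sU)$.
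So again $\fa=\colim\fa_m$.

Dilation of $D$ extends to an action of the monoid $\bA^1$ on $X=\sU\times_{\sZ}\sZ^+_\sigma$, which contracts $X$ onto $\sZ^+_\sigma$.
Say that a sheaf $M$ has \emph{order $\ge w$} if, for every affine $S\to X$, its pullback along the action map $\bA^1\times S\to X$ is a graded module concentrated in degrees $\ge w$.
We use the same term on $X^\flat$, with dilations fixing $\hbar$.
The condition is stable under colimits and extensions, and orders add under tensor product.
Tautological sheaves have finite order, $\fa$ has order $\ge0$, and the order of $\fa/\fa_m$ tends to infinity with $m$.

\begin{lem}\label{lem:contract}
\begin{enumerate}
\item If $M$ has order $\ge w$, then $\Gamma(M)$ is concentrated in total $(p,q)$-degree $\ge w$.
\item Let $G$ be a sheaf on $\sZ^+_\sigma$ on which dilations act trivially. The sections of its pullback to $X$ do not change on restriction to the formal neighborhood of $\sZ^+_\sigma$. In each $(p,q)$-weight they have a finite filtration, natural in $G$, with graded pieces coming from $\Gamma(\sZ^+_\sigma,\Sym(\LL_Y\otimes\fm^\vee)\otimes G)$, where $\fm^\vee=\bigoplus_{(a,b)\ne(0,0)}p^aq^b$.
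\end{enumerate}
\end{lem}

\begin{proof}
The bar resolution of the monoid action presents $X/\GG_m$ as a colimit of stacks $(\bA^1/\GG_m)\times S$.
This gives (1).

For (2), the projection onto degree $w$ is pullback along the action, followed by extracting the coefficient of $x^w$, where $x$ is the coordinate on $\bA^1$.
It factors through $\Spec\CC[x]/x^{w+1}\times X$, which the action sends into the formal neighborhood.
So restriction is invertible in degree $w$.
The neighborhood is a formal moduli problem over $\sZ_\sigma^+$ with a section and with tangent complex $\TT_Y\otimes\fm$, and (F2) gives the filtration.
\end{proof}

The case $w=0$ of this argument will be used again: if the monoid $\bA^1$ contracts a prestack onto a retract, then the $\GG_m$-invariant functions are the functions on the retract.

Call a sheaf $M$ on $X^\flat$ \emph{bounded} if it has finite order and its $v$-weights are bounded below.
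Call it \emph{admissible} if its $v$-weights are bounded below and
\[
\colim_m\Gamma(\cW\otimes\Sym^n\fa_m\otimes M)\xrightarrow{\ \sim\ }\Gamma(\cW\otimes\Sym^n\fa\otimes M)
\]
for all $n$ and all tautological $\cW$.

\begin{lem}\label{lem:adm}
Bounded sheaves, and their pushforwards along faces, are admissible.
For tautological $\cW$, the functor $M\mapsto\Hom(\iota_*\cW,\iota_*M)$ on admissible sheaves has an exhaustive filtration with graded pieces
\[
\colim_m\Hom\big(\cW\otimes\Sym^n(\fa_mv)^\vee,M\big).
\]
\end{lem}

\begin{proof}
The order of $\Sym^n\fa/\Sym^n\fa_m$ tends to infinity with $m$, and the same holds after pullback along a face.
So the first claim follows from Lemmas~\ref{lem:contract}(1) and~\ref{lem:gysin}.
For the second, apply (F2) to $\Hom(\cW,\iota^!\iota_*M)$.
The quotient by the $n$th step of the filtration has $v$-weights tending to infinity, and $\Hom(\cW,-)$ sees only finitely many $v$-weights.
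\end{proof}

\subsection{Volume forms}

Let $\cK$ be the thick subcategory of sheaves on $X^\sharp$ generated by the $\iota_*\cV$ with $\cV$ tautological.

\begin{dfn}
A \emph{volume form} on $X$ is an exact functor $I$ from $\cK$ to complexes of vector spaces such that $I(\iota_*\cV)\cong\Hom(\one,\cL\otimes\cV)$, naturally in $\cV$, for some invertible tautological $\cL$.
We call $\cL$ its \emph{twist}.
We extend $I$ to all sheaves by left Kan extension, and we put $\int M=\bigoplus_\chi I(\chi^{-1}M)$.
\end{dfn}

Thus $I$ is a filtered colimit of functors $\Hom(K,-)$ with $K\in\cK$.
In finite dimensions such a functor comes from a flat connection on the twisted canonical bundle of $X$ along the Lie algebroid $\fa$, and $\int\one$ is the complex of polyvector fields along $\fa$ with its divergence operator.

\begin{lem}\label{lem:vol}
Let $I$ be a volume form on $\sX_\sigma$ with twist $\cL$.
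\begin{enumerate}
\item If $M$ is admissible, then $\int\iota_*M\cong\Gamma(\cL\otimes M)$.
\item If $\iota^!M$ is bounded, then $\int M$ has an exhaustive filtration with graded pieces $\Gamma(\cL\otimes\Sym^n(\fn v)\otimes\iota^!M)$.
\item For a face $f\colon\sX_\tau\to\sX_\sigma$, the restriction $I'$ of $I\circ f_*$ to $\cK$ is a volume form on $\sX_\tau$ with twist $\cL_f\otimes f^!\cL$. The natural map $I'\to I\circ f_*$ is invertible on $\one$, and on $\iota_*M$ whenever $M$ is a bounded sheaf or the pushforward of one along a face.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:adm}, the functor $I\circ\iota_*$ on admissible sheaves is built by colimits from functors corepresented by tautological sheaves.
It is therefore left Kan extended from tautological sheaves.
So is $\Hom(\cL^{-1},-)$, and (1) follows.

Each $\Hom(K,-)$ with $K\in\cK$ commutes with a sequential colimit $M=\colim M_n$ as soon as the $v$-weights of $\iota^!(M/M_n)$ tend to infinity.
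Hence so does $I$.
Applying this to $M\otimes\one_{\le n}$ gives (2).

The first claim of (3) follows from (1) and Lemma~\ref{lem:gysin}.
On the stated class of $M$, both $I'\iota_*$ and $If_*\iota_*$ are corepresented by the inverse of the twist.
The map between them is invertible on tautological sheaves, so it is invertible by the Yoneda lemma.
Finally, both functors commute with $\one=\colim\one_{\le n}$, again by $v$-weights, and the graded pieces of $\one$ have the form just treated.
\end{proof}

The next two results are the foundation of the paper.
Their proofs are independent of Sections~\ref{sec:dual} and~\ref{sec:cons}, and we give them in Appendices~\ref{app:exist} and~\ref{app:unique}.

\begin{prop}\label{prop:exist}
There is a volume form $I_U$ on $\sU$ with twist $\one$.
\end{prop}

\begin{prop}\label{prop:unique}
Two volume forms on $\sX_\sigma$ with isomorphic twists are isomorphic.
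The space of endomorphisms of a volume form is the discrete set $\CC$.
\end{prop}

\subsection{Perturbative operators}

The subtorus $T'\subset T$ on which all $t_i=1$ acts trivially on $Z$.
Let $\cG$ be a sheaf on $Z_\dR$, that is, a $D$-module, on which $T'$ acts trivially.
Evaluation at the origin gives a map $\rho\colon\sU^\sharp\to Z_\dR$, and we set
\[
\HH(\cG)=\Big(\int_U\rho^!\cG\Big)\Big|_{\hbar=1}.
\]

\begin{dfn}\label{dfn:obs}
Let $j_E$ and $j_M$ be the open embeddings of $Z_E$ and $Z_M$.
The \emph{perturbative operators} are $\Obs_E=\HH(j_{E*}\one)$ and $\Obs_M=\HH(j_{M*}\one)$.
\end{dfn}

By Lemma~\ref{lem:vol}(2), $\Obs_E$ is filtered by loop order.
Its associated graded consists of the sections of $\Sym(\fn)$ on the electric locus.
By Lemma~\ref{lem:contract}(2) and the residue pairing, these are the functions on jets of maps to $T^*[1]Y_E$, so this is the classical BRST complex.
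The same holds for $\Obs_M$.

The same two lemmas show that in each weight $\HH(\cG)$ has a finite filtration, natural in $\cG$, whose graded pieces are summands of $\Gamma(Z,\cV\otimes\cG)$.
Here $\cV$ is a tensor product of the \emph{letters}
\begin{equation}\label{letters}
\LL_Z\,p^aq^b\ \ (a+b>0),\qquad
\TT_Z[-1]\,p^{a+1}q^{b+1},\qquad
E^\vee[-1]\,\frac{p^{a+1}q^{b+1}}{s_i},\qquad
E\,s_i\,p^aq^b,
\end{equation}
with $a,b\ge0$.
In particular $\HH$ commutes with limits, one weight at a time.

Define the \emph{$R$-degree} of a weight by $\deg p=\deg q=1$, $\deg s_i=2\tN/F$ and $\deg t_i=0$.
Since $0<2\tN/F<2$, every letter has positive degree.
So only finitely many products of letters have a given $R$-degree.

\begin{lem}\label{lem:strata}
Fix a weight $\chi$ and a sign $\pm$.
There is a number $k_0$ with the following property.
Suppose that the restriction of $\cG$ to each stratum $S^\pm_k$ is a finite extension of shifts of $\one$.
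Then $\HH(\cG)_\chi$ is finite dimensional, and it vanishes if these restrictions vanish for all $k\le k_0$.
\end{lem}

\begin{proof}
The sheaf $\cG$ is the limit of its restrictions to the open substacks $Z^{\le k}$.
The successive fibers of this tower are finite extensions of shifts of the local cohomology of $\one$ along the strata.
Finitely many products of letters contribute in weight $\chi$, and Lemma~\ref{lem:window}(2) applies to each of them.
\end{proof}

\section{The instanton complex and its two expansions}\label{sec:dual}

We first compare the volume forms that a Hecke stack inherits from its different vertices.
Then we glue, and prove the Main Theorem.

\subsection{The axial anomaly}

Let $\lambda$ be the graded line $(pq)^{N-F}\mathbf{st}\,[2F-2N]$.
Note that its $R$-degree is zero.

\begin{lem}\label{lem:axial}
Let $\sigma=\{0,j\}$, and let $\cL^+$ and $\cL^-$ be the lines $\cL_f$ for the faces to $j$ and to $0$.
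Then $\cL^-\cong\lambda^j\cL^+$.
\end{lem}

\begin{proof}
For the face to $j$, the tangent complex of $f_0$ is $\Hom(C',W)$.
Here $C'$ has rank $N-F-j$ and determinant $\mathbf t^{-1}\det W^{-1}$.
So
\[
\omega_{f_0}=\mathbf t^{-j}\det W^{F-N}\,[j(N-F-j)].
\]
The bundle $\nu$ contributes $\big((pq)^F/\mathbf s\big)^j\det W^{-F}[-jF]$.
Therefore
\[
\cL^+=\big((pq)^F/\mathbf{st}\big)^j\det W^{-N}\,[j(N-2F-j)].
\]
For the face to $0$ we have $\nu=0$.
The tangent complex is $\Hom(W,B/W)$, where $B=pq\,E[-1]$ has rank $-N$ and determinant $(pq)^{-N}$.
So
\[
\cL^-=(pq)^{Nj}\det W^{-N}\,[-j(N+j)].\qedhere
\]
\end{proof}

The powers of $\det W$ agree, so the two ends of a modification differ only by a constant.
This is what allows us to glue.

\subsection{Gluing}

Let $I_\sigma$ be the volume form on $\sX_\sigma$ obtained from $\lambda^{\max\sigma}I_U$ along the face to the largest vertex.
For a face $f\colon\sX_\tau\to\sX_\sigma$, the volume forms $I_\tau$ and $I_\sigma f_*$ have isomorphic twists.
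Indeed, the lines $\cL_f$ are multiplicative under composition, so this follows from Lemma~\ref{lem:axial} applied to $\{\max\sigma,\max\tau\}$.

Consider the $\infty$-category over $\Sigma^{\rm op}$ with objects $(\sigma,I_\sigma)$, in which a morphism over $f$ is a natural transformation $I_\tau\to I_\sigma f_*$.
Such a transformation is determined on $\cK$.
So by Proposition~\ref{prop:unique} each space of morphisms over a face is a discrete one-dimensional vector space.
By Lemma~\ref{lem:vol}(3), a composite of nonzero morphisms is nonzero.
The nonzero morphisms therefore form an ordinary category, which is a central extension of $\Sigma^{\rm op}$ by $\CC^\times$.

The group $\ZZ$ acts on this extension, by translating $\sigma$ and tensoring with $\lambda$.
The poset $\Sigma$ is directed and hence contractible.
Since $H^2(\ZZ,\CC^\times)=0$, the extension has an equivariant splitting.
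Up to isomorphism the splittings form a torsor for $H^1(\ZZ,\CC^\times)=\CC^\times$.
Choose one.
Together with the counits $f_*\one\to\one$, it makes
\[
\cH_\sigma=\Big(\int_\sigma\one\Big)\Big|_{\hbar=1}
\]
into a functor on $\Sigma^{\rm op}$, with isomorphisms $\lambda\cH_\sigma\cong\cH_{\sigma+1}$.

\begin{dfn}\label{dfn:H}
The \emph{instanton-corrected local operators} are
\[
\cH=\colim_{\sigma\in\Sigma^{\rm op}}\cH_\sigma .
\]
The operator $\Lambda\colon\lambda\cH\to\cH$ is induced by translation.
\end{dfn}

Changing the splitting rescales $\Lambda$.
Functions on $\cY$ pull back compatibly to every $\sX_\sigma^\sharp$, so they act on the whole diagram and on $\cH$.

\subsection{Reduction to one vertex}

Let $\cG^\pm_\sigma$ be the pushforward of $\one$ along $(Z^\pm_\sigma)_\dR\to Z_\dR$.

\begin{prop}\label{prop:reduce}
There are isomorphisms
\[
\lambda^{\max\sigma}\,\HH(\cG^+_\sigma)\ \cong\ \cH_\sigma\ \cong\ \lambda^{\min\sigma}\,\HH(\cG^-_\sigma).
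\]
The first is natural for faces that keep the largest vertex, and the second for faces that keep the smallest.
\end{prop}

\begin{proof}
We treat both signs together, and omit the sign and the power of $\lambda$.
Let $f\colon\sX_\sigma\to\sU$ be the face in question, and let $\mathsf g\colon\sZ_\sigma\to\sZ$ be the map of which it is a base change.
By Lemma~\ref{lem:vol}(3), $\int_\sigma\one\cong\int_Uf_*\one$.
The map $\sX_\sigma^\sharp\to\sU^\sharp$ factors through $\sU^\sharp\times_{Z_\dR}(Z_\sigma)_\dR$.
This gives a map $f_*\one\to\rho^!\cG_\sigma$, natural in $\sigma$.
We must show that $\int_U$ makes it invertible at $\hbar=1$.

By base change, $\iota^!f_*\one$ is pulled back from a filtered sheaf $G_\bullet$ on $\sZ$, namely the pushforward of $\one$ from the deformation to the normal bundle of $\mathsf g$.
We have $\gr_nG=\mathsf g_*\Sym^n(\TT_{\mathsf g}[1])$, and $G_\infty=\colim G_n$ is the pullback of $\cG_\sigma$.
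On $\sU$ the complex $\fn$ has order $\ge2$, so the filtration of Lemma~\ref{lem:vol}(2) is finite in each $T$-weight.
By that lemma and Lemma~\ref{lem:contract}(2), it is enough to show that
\begin{equation}\label{interchange}
\colim_n\Gamma(\sZ,\cV\otimes G_n)\to\Gamma(\sZ,\cV\otimes G_\infty)
\end{equation}
is an isomorphism for tautological $\cV$.

First replace $\sZ$ by the quasi-compact open substack $\sZ^{\le k}$.
The complex $\TT_{\mathsf g}[1]$ is perfect of amplitude $[-1,0]$, so the $G_n$ are cohomologically bounded below there, uniformly in $n$.
The functions of degree $r$ in $\psi$ lie in cohomological degrees $\ge r$.
Taking sections therefore commutes with the colimit, and \eqref{interchange} holds on $\sZ^{\le k}$.

It remains to pass to the limit in $k$.
Fix a weight.
By Lemma~\ref{lem:gysin}, $\Gamma(\sZ^{\le k},\cV\otimes\gr_nG)$ is computed on $\sZ_\sigma$.
The complex $\TT_{\mathsf g}[1]$ is an extension of $\TT_g[1]$ and $\nu[1]$.
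The algebra $\Sym(\nu[1])$ is finite, and the exponents of the $s_i$ then bound the degree in $\psi$.
So Lemma~\ref{lem:window}(1) shows that these sections vanish for $n\ge n_0$, where $n_0$ does not depend on $k\le\infty$.
Thus both sides of \eqref{interchange} are the limits of their restrictions to the $\sZ^{\le k}$.
\end{proof}

Over the stratum $S^\pm_k$, the reduced stack underlying $Z^\pm_\sigma$ is a bundle of partial flags in a vector bundle of rank $k$.
It is empty when the width of $\sigma$ exceeds $k$.
The homology of a flag bundle is constant along the base, so Lemma~\ref{lem:strata} applies to $\cG^\pm_\sigma$.

\subsection{Proof of the Main Theorem}

Fix a weight $\chi$.

\emph{Finiteness.}
We claim that $(\cH_\sigma)_\chi$ is finite dimensional, and is zero for all but finitely many $\sigma$.
If $\max\sigma=n$, it is a shift of $\HH(\cG_\sigma^+)$ in weight $\chi\lambda^{-n}$.
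The $R$-degree of this weight does not depend on $n$.
Hence finitely many products of letters can contribute, and they have finitely many $T'$-weights.
The character $\lambda$ is nontrivial on $T'$, while $T'$ acts trivially on $Z$ and on $\cG_\sigma^+$.
So only finitely many $n$ occur.
For each of them Lemma~\ref{lem:strata} bounds the width of $\sigma$ and gives finite dimensionality.
This proves the claim.

\emph{The electric expansion.}
The complex $\cH$ is the realization of the semi-simplicial complex whose $m$-simplices are $\bigoplus_{|\sigma|=m+1}\cH_\sigma$.
Filter it by the subcomplexes on which $\sigma\subset[n,\infty)$.
By the claim this filtration is finite in weight $\chi$.
Its $n$th graded piece is the total cofiber of the cube of those $\sigma$ with $\min\sigma=n$.
By translation we may take $n=0$, and by the claim we may restrict to $\sigma\subset[0,j_0]$ for any large $j_0$.
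Proposition~\ref{prop:reduce} identifies the graded piece with $\HH(\cG)_\chi$, where $\cG$ is the total cofiber of the cube
\[
\sigma\mapsto\cG^-_\sigma,\qquad 0\in\sigma\subset[0,j_0].
\]

Restrict $\cG$ to $S^-_k$.
For $k=0$ only $\sigma=\{0\}$ contributes, and we get $\one$.
For $1\le k\le j_0$, the terms with $\max\sigma>k$ vanish.
The remaining terms come in pairs $\sigma\cup\{k\}\supset\sigma$, with $\max\sigma<k$.
The map within each pair is an isomorphism, since a flag in a bundle of rank $k$ extends uniquely by the whole bundle.
So the restriction of $\cG$ is zero.
Thus the cone of $\cG\to j_{E*}\one$ vanishes on all the strata with $k\le j_0$.
For $j_0\ge k_0$, Lemma~\ref{lem:strata} gives $\HH(\cG)_\chi=(\Obs_E)_\chi$.

\emph{The magnetic expansion.}
Filter instead by the subcomplexes on which $\sigma\subset(-\infty,n]$.
The $n$th graded piece is the total cofiber of the cube of those $\sigma$ with $\max\sigma=n$.
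The same argument, with $\cG_\sigma^+$ and $S^+_k$, identifies it with $\Lambda^n\Obs_M$.

For the last assertion of the theorem, transfer each filtered complex to the cohomology of its associated graded.
It suffices to do so for one weight in each orbit of $\Lambda$, and to extend $\Lambda$-linearly.
\qed

\section{Some consequences of the duality}\label{sec:cons}

We record the shadow of the theorem on characters.
We then look at the case in which one side is free, where the corrections can be seen directly.

\subsection{The superconformal index}

Let $\Gamma_e(x)=\prod_{a,b\ge0}(1-p^{a+1}q^{b+1}/x)/(1-p^aq^bx)$ be the elliptic gamma function, and put $c=\prod_{a\ge1}(1-p^a)(1-q^a)$.
Evaluating the letters \eqref{letters} on $Z_E$ and on $Z_M$ shows that the characters of $\Obs_E$ and $\Obs_M$ are the expansions of
\begin{align*}
I_E&=\frac{c^{N-1}}{N!}\oint_{\prod x_a=1}\frac{\prod_{a,i}\Gamma_e(t_i/x_a)\,\Gamma_e(s_ix_a)}{\prod_{a\ne b}\Gamma_e(x_a/x_b)},\\
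I_M&=\prod_{i,j}\Gamma_e(s_it_j)\ \frac{c^{\tN-1}}{\tN!}\oint_{\prod y_a=\mathbf t}\frac{\prod_{a,i}\Gamma_e(y_a/t_i)\,\Gamma_e(pq/s_iy_a)}{\prod_{a\ne b}\Gamma_e(y_a/y_b)} .
\end{align*}
Here $x_a$ and $y_a$ are the Chern roots of $E$ and $K$, and the integrals are against normalized invariant measure.

\begin{cor}
If $\mathbf{st}=(pq)^{F-N}$, then $I_E=I_M$.
\end{cor}

\begin{proof}
The operator $\Lambda$ has even degree.
By the Main Theorem, the sum of the coefficients of either series over the weights $\chi\lambda^{n}$, $n\in\ZZ$, is the Euler characteristic of $\cH_\chi$.
\end{proof}

This is Rains's transformation between the root systems $A_{N-1}$ and $A_{\tN-1}$ \cite{Rai}.
No identity between special functions was used in our argument.

\subsection{A gauge theory that is free}

The complement of $Z_E$ has codimension $N+1\ge2$.
So the baryons, which are the maximal minors of $Q$, extend to functions on $Z$.
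Their modes are functions on $\cY$.
They act on $\cH$ and preserve both filtrations.

For $N=1$ the electric theory is a $\beta\gamma$ system, and it should receive no corrections at all.
Our definition passes this test.

\begin{cor}
For $N=1$, we have $H^*(\cH)\cong\mathcal F[\Lambda^{\pm1}]$ as graded vector spaces, where $\mathcal F$ is the Fock space of the $\beta\gamma$ system with $2F$ chiral fields.
Thus the instanton-corrected $SU(F-1)$ magnetic theory has the local operators of a free theory.
\end{cor}

\begin{proof}
The trivialization $E\cong\cO$ over $Z_E$ extends to a map $E\to\cO$ on $Z$, because $E^\vee$ has amplitude $[0,1]$ and the complement has codimension two.
Hence the modes of $Q$ and of $\psi$ are functions on $\cY$.

The associated graded of $\Obs_E$ for loop order is $\mathcal F=\CC[\gamma,\beta]$, where $\gamma$ stands for the Taylor coefficients of $Q$ and $\psi$, and $\beta$ for a basis of $\fn$.
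By (F2), the modes act on it by multiplication by the $\gamma$ and by the derivatives $\partial_\beta$.
An endomorphism of $\mathcal F$ that commutes with these is a formal series in $\gamma$ and $\partial_\beta$.
Define baryon number by $t_i\mapsto1$ and $s_i\mapsto-1$.
Every $\gamma$ and every $\partial_\beta$ has baryon number one, so an odd endomorphism of baryon number zero vanishes.

It follows that the spectral sequence for loop order degenerates.
The loop filtration on $H^*(\Obs_E)$ is then the filtration by the order of nilpotence of the annihilation modes, so the instanton differentials preserve it.
They have baryon number zero, since $\lambda$ does.
The same argument shows that their leading terms vanish, and so they are zero.
\end{proof}

\begin{eg}
Let $N=1$ and $F=2$, and consider the weight $s_1s_2t_1t_2$.
By the corollary, $H^0(\cH)$ is one-dimensional in this weight, corresponding to $Q_1Q_2\widetilde Q_1\widetilde Q_2$.
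On the other hand $H^0(\Obs_M)$ is spanned by $M_{11}M_{22}$ and $M_{12}M_{21}$.
These are cycles for every $d_{M,n}$, as the possible targets would have negative $(p,q)$-degree.
So a magnetic instanton differential must hit a quadric in the mesons.
This is the effect that Seiberg's instanton superpotential $\det M$ is expected to have.
\end{eg}

\appendix

\section{Cancelling the gauge anomaly}\label{app:exist}

We prove Proposition~\ref{prop:exist} in two steps.
We first add an adjoint field $\Phi$.
The enlarged target is then a degeneration of a de Rham stack, and it has no anomaly for the same reason that the chiral de Rham complex has none \cite{KV1}.
We then remove $\Phi$ by giving it a mass, as in the regularization of Arkani-Hamed and Murayama \cite{AHM}.
The use of a quotient category below is in the spirit of \cite{BP}.

\subsection{A family of targets}

Let $B$ be the formal disk with coordinates $e_0,\dots,e_F$ of weights $u_0^{-1},\dots,u_F^{-1}$, and put $e=e_0\cdots e_F$.
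For $R$ over $B$, let a point of $\YY(R)$ be a point $E\in P(R/e)$ together with sections $Q_i$ of $E\otimes R/e_i$, for $1\le i\le F$.
All quotients are derived.
There is an evident map $Z\times B\to\YY$.

At the origin of $B$, each quotient becomes $R\oplus R[1]$, and $R/e\to R/e_i$ factors through $R$.
So the special fiber $\YY_0$ is the total space of $\End_0(E)[2]$ over $Y$, where $\End_0$ denotes traceless endomorphisms.
The new field $\Phi$ has weight $u=u_0\cdots u_F$, and $\psi_i$ has weight $t_iu_i$.
Setting $s_i=pq/t_iu_i$ identifies the torus of the family with $T\times\GG_m$, where the last factor scales $\Phi$.

The complex $\TT_{\YY/B}$ is an extension of pushforwards of $\End_0(E)[1]$ and of $E$ from the divisors $e=0$ and $e_i=0$.
It is therefore perfect, and $e$ acts on it nilpotently.
Over $Z\times0$, its weights have nonpositive exponents in all the $u_i$.

Let $\UU$ be the completion of $\Map(D,\YY)$ along $U\times B$.
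We apply the definitions of Section~\ref{sec:vol} to $\UU\to\Map(D^\circ,\YY)$.
Tautological sheaves are now generated by characters, by the value $\TT$ of $\TT_{\YY/B}$ at the origin of $D$, and by its dual.
Lemmas~\ref{lem:contract}(1), \ref{lem:adm} and~\ref{lem:vol}(1),(2) hold for bounded sheaves, with the same proofs.

Let $\cN$ be the thick subcategory generated by the sheaves $\chi\,(\TT^\vee)^{\otimes r}$, where $r\ge1$ and $\chi$ is a monomial in $p,q,t_i,v$.

\begin{lem}\label{lem:orth}
$\Hom(\one,\cW)=0$ for $\cW\in\cN$.
\end{lem}

\begin{proof}
The graded module $H=\Gamma(\cW)$ is complete in the $e_i$.
Its reduction modulo all of them is the space of sections on the special fiber $\UU_0^\flat$.
Apply (F2) to $U\to\UU_0$.
The tangent complex of this map has nonpositive exponents in the $u_i$, and $\cW$ has nonnegative ones.
So the reduction has nonnegative exponents.

By completeness in the other variables, $H/e_i$ has nonnegative exponents in $u_i$.
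Hence $e_i$ is invertible on every weight space whose $u_i$-exponent is $\le0$.
Every power of $e$ is therefore an isomorphism from the invariant part of $H$ to some other weight space.
But $e$ is nilpotent on $\cW$.
\end{proof}

\begin{lem}
The functor $I=\Hom_{\cK/\iota_*\cN}(\iota_*\one,-)$ is a volume form on $\UU$ with twist $\one$.
\end{lem}

\begin{proof}
Consider exact functors on tautological sheaves, and let $\mathcal R$ be the localizing subcategory generated by the $\Hom(\cW,-)$ with $\cW\in\cN$.
By Lemma~\ref{lem:adm}, the functor $\Hom(\iota_*\cW,\iota_*-)$ lies in $\mathcal R$ for $\cW\in\cN$.
So does the cone of $\Hom(\one,-)\to\Hom(\iota_*\one,\iota_*-)$.
The cone of $\Hom(\iota_*\one,-)\to I$ is a colimit of functors corepresented by objects built from $\iota_*\cN$.
Hence the cone of $\Hom(\one,-)\to I\circ\iota_*$ lies in $\mathcal R$.
Both of these functors vanish on $\cN$, the first by Lemma~\ref{lem:orth} and the second by construction.
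So the cone is also right orthogonal to $\mathcal R$, and it is zero.
\end{proof}

\subsection{The mass term}

Precompose $\int$ with pushforward from the special fiber $\UU_0^\sharp$, and remove the constant line that (F3) introduces.
We obtain a functor $J$ on sheaves on $\UU_0^\sharp$.
It satisfies $J(\iota_*M)=\Gamma(M)$ for bounded $M$, and it commutes with the colimits used in Lemma~\ref{lem:vol}(2).

The expression $\Omega={\rm Res}\,\tr(\Phi^2)\,dz_1dz_2$ is a function of cohomological degree $3$ on $\Map(D^\circ,\YY_0)$, and it vanishes on $\Map(D,\YY_0)$.
So $\Omega/\hbar$ is a function on $\UU^\sharp_0$, of weight $u^2/pqv$.
Let $\pi\colon\UU^\sharp_0\to\sU^\sharp$ forget $\Phi$.
For $K\in\cK$ on $\sU^\sharp$, the complex $J(\pi^!K)$ is a graded module over the exterior algebra on $\Omega/\hbar$.
Let $H_a(K)$ be its component of weight $(pqv/u^2)^a$.
We define $I_U(K)$ to be the totalization of
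\[
\cdots\to H_{a}(K)\xrightarrow{\ \Omega/\hbar\ }H_{a-1}(K)\to\cdots ,
\]
with degrees normalized at $a=0$.

Let $K=\iota_*\cV$.
The stack $\UU_0$ is the formal total space over $\sU$ of $L=\Gamma(D,\End_0E)[2]$.
The $\Phi$-directions of the normal complex are $\fn_\Phi=R\Gamma_0(D,\End_0E)[3]$.
By (F2), $J(\pi^!K)$ is filtered with graded pieces
\begin{equation}\label{pieces}
\bigoplus_{n'}\Gamma\big(\sU^\flat,\mathcal Hom(\Sym^{n'}L,\ \Sym^n(\fn_\Phi v)\otimes\cV)\big),
\end{equation}
where the summand $(n,n')$ has $u$-exponent $n'-n$.
If the $v$-weights of $\cV$ are $\ge-b$, a contribution to $H_a$ needs $n-n'=2a$ and $0\le n\le a+b$.
This forces $|a|\le b$.
So the totalization is finite, and it is zero when $b<0$.

The term $n=n'=0$ gives a natural map
\[
\Hom(\one,\cV)\to I_U(\iota_*\cV),
\]
because $\Omega/\hbar$ vanishes on $\UU_0^\flat$.
We must show that it is invertible.
Both sides vanish when $\cV$ has positive $v$-weights.
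So it suffices to treat $\cV=\cV_0v^{-b}/\hbar$, with $\cV_0$ pulled back from $\sU$ and $b\ge0$.
Then $H_a$ is the single term of \eqref{pieces} with $n=b+a$ and $n'=b-a$.

The trace form on $\End_0E$ is nondegenerate, since $N\ne0$.
Up to a character, the residue pairing therefore identifies the dual of $L/\fm^mL$ with the $m$th stage of $\fn_\Phi[-3]$.
The remainders do not contribute in a fixed weight once $m$ is large, by the proof of Lemma~\ref{lem:contract}(1).
Indeed, on $\bA^1\times S$ the complex $\fm^mL$ is built from projective modules generated in degrees $\le-m$.
By (F2), the map $H_a\to H_{a-1}$ is contraction with the differential of $\Omega$.
It is thus induced by the Koszul differential on
\[
\Sym(\fn_\Phi)\otimes\Sym(\fn_\Phi[-3])
\]
in total polynomial degree $2b$.
For $b>0$ this complex is split exact, so $I_U(\iota_*\cV)=0=\Hom(\one,\cV)$.
For $b=0$ it is $\cO$, and our map is the identity.
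Hence $I_U$ is a volume form with twist $\one$. \qed

\section{Rigidity from the large $N$ limit}\label{app:unique}

We prove Proposition~\ref{prop:unique}.
We first show that volume forms differ by line bundles, and then compute the cohomology that classifies these.
Throughout, $X=\sX_\sigma$.

\subsection{Volume forms and line bundles}

\begin{lem}\label{lem:torsor}
Fix a volume form $I$ with twist $\cL$.
There is a fully faithful functor $I'\mapsto\cM(I')$ from volume forms to sheaves on $X^\sharp$, and $\iota^!\cM(I')\cong\cL'\otimes\cL^{-1}$ when $I'$ has twist $\cL'$.
\end{lem}

\begin{proof}
For tautological $\cV$ put $\cV^*=(\cL\otimes\cV)^\vee$.
If $K\in\cK$, then $\iota^!K$ is bounded.
So the projection formula and Lemma~\ref{lem:vol}(1) give
\[
I(\iota_*\cV\otimes K)\cong\Hom(\iota_*\cV^*,K).
\]
Hence $K\mapsto I(K\otimes-)$ defines a functor $\cK\to\cK^{\rm op}$, which is adjoint to itself by the symmetry of $\otimes$.
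The displayed isomorphism is given by the image of the coevaluation under $\iota_*(\cV\otimes\cV^*)\to\iota_*\cV\otimes\iota_*\cV^*$, and this description is symmetric in $\cV$ and $\cV^*$.
So the biduality map is invertible on generators, and our functor is an equivalence.
Thus every exact functor $I'$ on $\cK$ is $\colim I(K_\alpha\otimes-)$ for a unique ind-object $\{K_\alpha\}$ of $\cK$.
Let $\cM(I')=\colim K_\alpha$.

Let $y$ be the restricted Yoneda functor from sheaves on $X^\flat$ to ind-objects of the tautological category.
By Lemma~\ref{lem:adm}, for $K\in\cK$ the sheaf $\iota^!K$ is the colimit of the ind-object $y(\iota^!K)$.
If $I'$ is a volume form and $\cW$ is tautological, then
\[
\colim\Hom(\cW,\iota^!K_\alpha)=I'(\iota_*\cW^*)=\Hom(\cW,\cL'\otimes\cL^{-1}).
\]
So $\colim y(\iota^!K_\alpha)=y(\cL'\otimes\cL^{-1})$, and therefore $\iota^!\cM(I')=\cL'\otimes\cL^{-1}$.
The same display now shows that $\colim\Hom(K,K_\alpha)=\Hom(K,\cM(I'))$ for all $K\in\cK$.
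This gives full faithfulness.
\end{proof}

\begin{lem}\label{lem:coh}
On both $X^\sharp$ and $X^\flat$, the complex $\Hom(\one,\one)$ has $H^{<0}=0$ and $H^0=\CC$.
On $X^\sharp$ it also has $H^1=0$.
\end{lem}

These two lemmas imply the proposition.
A sheaf $\cM$ with $\iota^!\cM\cong\one$ is a descent datum on $\one$ along $\iota$.
Taking logarithms, such data are classified by $H^1$ of the invariant functions on $X^\sharp$ relative to $X^\flat$.
This group vanishes by Lemma~\ref{lem:coh}, so $\cM\cong\one$.
Thus all volume forms with the same twist as $I$ correspond to $\one$, whose space of endomorphisms is $\CC$.

\subsection{Proof of Lemma~\ref{lem:coh}}

By (F2), the invariant functions on $X^\sharp$ are the $T$-invariant functions on the formal completion of $\cY$ along $X$.
These have a complete decreasing filtration, whose $n$th step consists of the functions on $X^\sharp$ of weight $v^{-n}$.

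\emph{Step 1: removing matter and jets.}
Scaling $Q$ and $\psi$ is an action of the monoid $\bA^1$ on the map $X\to\cY$, so invariant functions do not depend on these fields.
Let $P_\sigma$ be the stack of flags of quotients of $E\in P$.
Apply Lemma~\ref{lem:contract}(2), with $F=0$, to the tautological complexes $\Sym^n(\fa_m[1])^\vee$, and pass to the limit over $m$ and $n$.
We find that we may replace $X$ by the constant maps $P_\sigma$.
So we must study the functions of rotation weight zero on the completion $\widehat P_\sigma$ of $\Map(D^\circ,P)$ along $P_\sigma$.
We begin with the analogous completion $\widehat\cP_{N,\sigma}$, in which the determinant is not trivialized.

\emph{Step 2: independence of the rank.}
Consider the stack of maps $\cO\to E$ with $E\in\cP_{N+1}$.
Passing to the cone identifies it with the stack of maps $C\to\cO[1]$ with $C\in\cP_N$.
It is therefore linear over both $\cP_{N+1}$ and $\cP_N$.
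The same holds once we add a flag of quotients of $C$, and for maps from $D^\circ$.
The group $\GG_m$ acting on $\cO$ scales the fibers of one projection, and its inverse scales those of the other.
So both projections identify the functions on the base with the invariant functions upstairs.
Hence $E\mapsto E\oplus\cO$ induces an isomorphism of filtered complexes
\[
\cO(\widehat\cP_{N+1,\sigma})\cong\cO(\widehat\cP_{N,\sigma}).
\]

\emph{Step 3: restriction to vector bundles.}
The $n$th graded piece of $\cO(\widehat\cP_{N,\sigma})$ is built from products of spaces of sections of monomials of length at most $2n$.
By Lemma~\ref{lem:window}(1), these are built from sections, on $\cP_{N-j}$, of monomials whose length is bounded independently of $N$.
Apply Lemma~\ref{lem:window}(2), with $F=0$ and $r=N-j$, to the shifted dual of the universal complex.
For $N\gg n$ all the strata with $k\ge1$ contribute zero.
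So modulo the $n$th step of the filtration, and for large $N$, we may restrict to the open substack where $E$ is a vector bundle.
By Step 2, $\cO(\widehat\cP_{N,\sigma})$ is the limit, as the rank tends to infinity, of the functions on these open substacks.
The zeroth graded piece is $\CC$.

Put $A=R\Gamma(D^\circ,\cO)$.
Without the flag, the functions on the open substack are the relative cochains $C^*(\gl_N(A),\gl_N)$.
These lie in nonnegative degrees, since $A$ has cohomology in degrees $0$ and $1$ only.
The flag contributes the de Rham cohomology of a flag variety, which does not affect degrees $\le1$.

\emph{Step 4: cyclic homology.}
The theorem of Loday-Quillen and Tsygan \cite[Ch.~10]{Lod}, whose proof applies equally to dg algebras, states that
\[
H_*(\gl_\infty(A),\gl_\infty)\cong\Sym\big(\overline{HC}_*(A)[1]\big).
\]
By \cite{Wei}, $HC_n(A)=\bigoplus_{i\ge0}H^{2i-n}(D^\circ,\Omega^{\le i})$.
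The generators of homological degree $\le1$ are thus of three kinds:
\[
H^1(\cO)\ \text{in degree }0,\qquad
H^0(\cO)/\CC\ \text{in degree }1,\qquad
H^1(\Omega^1)/dH^1(\cO)\ \text{in degree }1 .
\]
The summands with $i\ge2$ give nothing in this range, as the de Rham cohomology of $D^\circ$ lies in degrees $0$ and $3$.
Generators of the first and third kinds have strictly positive total $(p,q)$-degree.
So a class of weight zero and degree $\le1$ cannot involve the third kind.
The trace maps the subalgebra generated by the first two kinds isomorphically onto $H_*(\gl_1(A),\gl_1)$.
Dually, every class in $H^{\le1}(\widehat\cP_{N,\sigma},\cO)$ of weight zero is pulled back along the determinant
\[
\widehat\cP_{N,\sigma}\to\widehat{\mathcal B},
\]
where $\widehat{\mathcal B}$ is the completion of $\Map(D^\circ,B\GG_m)$ along $B\GG_m$.

\emph{Step 5: fixing the determinant.}
The tensor product map $\widehat P_\sigma\times\widehat{\mathcal B}\to\widehat\cP_{N,\sigma}$ is a $\mu_N$-gerbe, so it induces an isomorphism on functions.
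Restriction from $\widehat\cP_{N,\sigma}$ to $\widehat P_\sigma$ is therefore split surjective.
It sends the classes pulled back from $\widehat{\mathcal B}$ to constants.
This proves the assertions about $X^\sharp$.
In the same way, the invariant functions on $X^\flat$ are the functions on $P_\sigma$, and these are constants by Step 3. \qed

\end{document}
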